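# Hermitian forms on Dunkl systems and the sharp form of the Couwenberg–Heckman–Looijenga theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Couwenberg, Heckman and Looijenga construct ball quotients from Dunkl connections, assuming that the connection preserves a Hermitian form of hyperbolic type. We prove that in dimension at least three every Dunkl connection with positive weights preserves a Hermitian form. For weights less than one, we determine exactly when the form is hyperbolic. This replaces their hypothesis by a necessary and sufficient inequality. It also decides the nonzero curvature cases of a conjecture of de Borbon and Panov.

## 1. Introduction

### Setting

Let $V$ be a complex vector space of dimension $n+1\ge3$. Let $\mathcal H$ be an essential irreducible arrangement of hyperplanes $H=\ker\phi_H$, so that every endomorphism of $V$ preserving each $H$ is scalar. Put $V^\circ=V\setminus\bigcup H$, $U=\mathbb P(V^\circ)$ and $\omega_H=d\phi_H/\phi_H$. Let $E$ be the Euler vector field.

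An *edge* $L$ is an intersection of members of $\mathcal H$, and $L^\circ$ is the complement in $L$ of the smaller edges. The edge is *irreducible* if the hyperplanes containing it form an irreducible arrangement in $V/L$. For $\kappa\in\mathbb R^{\mathcal H}$ put
$$\kappa_L=\frac1{\operatorname{codim}L}\sum_{H\supset L}\kappa_H,\qquad\text{so that}\qquad \kappa_0=\frac1{n+1}\sum_H\kappa_H .$$

A *standard connection* with nonzero weights $\kappa_H$ is a connection on $TV^\circ$ of the form
$$\nabla=d-\sum_H\omega_H\rho_H,\qquad \rho_H\in\operatorname{End}V,\quad \ker\rho_H=H,\quad \operatorname{tr}\rho_H=\kappa_H .$$
It is a *Dunkl connection* if it is flat and $\rho_H=\kappa_H\pi_H$, where $\pi_H$ is the orthogonal projection onto $H^\perp$ for some inner product on $V$.

A flat Hermitian form $h$ on $TV^\circ$ is:

- *elliptic* if it is positive definite;
- *parabolic* if it is positive semidefinite with kernel $\mathbb CE$;
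- *hyperbolic* if it has signature $(n,1)$ and $h(E,E)<0$ everywhere.

These are the admissible forms of [CHL].

An irreducible edge $L$ satisfies the *Schwarz condition* if either $\kappa_L=1$, or $1-\kappa_L$ is rational with numerator $p_L$ and the system is invariant under the maps that fix $L$ pointwise and act on $L^\perp$ by $|p_L|$-th roots of unity. Let $G$ be the group generated by these symmetries, $\Gamma$ the holonomy group, and $V^f\subset V$ the locus of finite local holonomy.

### Previous results

The main theorem of Couwenberg, Heckman and Looijenga is the following.

**Theorem [CHL, 6.2].** *Let $\nabla$ be a Dunkl connection with weights in $(0,1)$. Assume:*

*(S) every $H\in\mathcal H$, and every irreducible one-dimensional edge $L$ with $\kappa_L>1$, satisfies the Schwarz condition;*

*(H) $\nabla$ has a flat hyperbolic form.*

*Then all irreducible edges satisfy the Schwarz condition, and $\Gamma$ is a lattice in $\mathrm U(n,1)$. The developing map induces an isomorphism $G\backslash V^f\cong\Gamma\backslash\mathbb L^-$, where $\mathbb L^-$ is the cone of negative vectors minus a locally finite family of hyperplanes. In particular, $\mathbb P(G\backslash V^f)$ is a hyperbolic orbifold whose completion is a ball quotient of finite volume.*

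Flat forms are constructed in [CHL, §3] for Lauricella systems and for reflection arrangements with invariant weights. For reflection groups transitive on their mirrors, the hyperbolic range of $\kappa_0$ is shown to reach at least the second coexponent. The exact range is found for Lauricella systems and for Coxeter groups with constant weights, and a separate check is reported for primitive groups.

Whether a flat form always exists is asked in [CHL, §3.2]. De Borbon and Panov [BP1] showed that the answer is no when $\dim V=2$.

Let $\mathcal D\subset\mathbb R_{>0}^{\mathcal H}$ be the set of positive weights of Dunkl connections. By [BP4, Theorem A and §4.2],
$$\mathcal D=\{\kappa\in K:\ \kappa_H>0\text{ for all }H,\ \ \kappa_L<\kappa_0\text{ for all edges }L\ne0\},\tag{1}$$
where $K$ is the kernel of the Hirzebruch quadratic form. Explicitly [BPV, §3.1], $K$ is defined by
$$(\tau_H-1)\kappa_H+\sum_{H':\ H\cap H'\text{ reducible}}\kappa_{H'}=(n-1)\kappa_0\qquad(H\in\mathcal H),\tag{2}$$
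where $\tau_H$ counts the irreducible codimension-two edges in $H$. Thus $\mathcal D$ is an open convex cone in a rational subspace, and it depends only on the matroid of $\mathcal H$.

De Borbon and Panov conjectured [BP2, §1] that every $\kappa\in\mathcal D\cap(0,1)^{\mathcal H}$ is realized by a Kähler metric of constant holomorphic sectional curvature on $\mathbb P^n$, with cone angles $2\pi(1-\kappa_H)$. They proved the flat case $\kappa_0=1$ in [BP3]. They also expect these arrangements to be rigid [BP2, §1].

### New results

Let $m=m(\mathcal H)$ be the least degree of the coefficients of a homogeneous polynomial vector field $Z$ that is tangent to every $H$ and satisfies $Z\wedge E\neq0$. This integer is at least $2$ and is computed by linear algebra. For a free arrangement it is the second smallest exponent. For a reflection arrangement it is the second coexponent.

**Theorem A.** *Let $\nabla$ be any Dunkl connection with weights in $(0,1)$ that satisfies (S). The conclusion of [CHL, 6.2] holds if and only if*
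$$1<\kappa_0<m(\mathcal H).$$
*If $\dim V=3$, it holds if and only if $\kappa_0>1$.*

This rests on two theorems that require no Schwarz condition and no symmetry.

**Theorem B.** *Suppose $\mathcal D\ne\emptyset$. There are endomorphisms $\rho_H^\kappa$, depending linearly on $\kappa\in K$, vanishing on $H$ and of trace $\kappa_H$, such that:*

1. *$\nabla^\kappa=d-\sum\omega_H\rho^\kappa_H$ is flat;*
2. *if no $\kappa_H$ is zero, $\nabla^\kappa$ is the only flat standard connection with weights $\kappa$;*
3. *$\nabla^\kappa$ has a nonzero flat Hermitian form.*

*In particular, every Dunkl connection with positive weights in dimension at least three preserves a nonzero Hermitian form.*

**Theorem C.** *Let $\kappa\in\mathcal D\cap(0,1)^{\mathcal H}$. Then $\nabla^\kappa$ has an elliptic form if $\kappa_0<1$, and a parabolic form if $\kappa_0=1$. It has a hyperbolic form if and only if $1<\kappa_0<m$. For $n=2$ the inequality $\kappa_0<m$ always holds.*

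For $\epsilon=\pm1$, consider the model Kähler form $\epsilon\, i\partial\bar\partial\log(1+\epsilon|w|^2)$, and for $\epsilon=0$ the form $i\partial\bar\partial|w|^2$. A *cone metric of type $\kappa$* is a Kähler metric on $U$ that is locally isometric to one of these models and has the following behaviour along the hyperplanes. Near each point of $\mathbb P(H^\circ)$ it is the pullback of the model by $(z_1^{1-\kappa_H},z_2,\dots,z_n)$, for centred holomorphic coordinates with $H=\{z_1=0\}$. We read the conjecture in this sense and do not study the metric completion along deeper strata.

**Corollary D.** *For $\kappa\in\mathcal D\cap(0,1)^{\mathcal H}$, a cone metric of type $\kappa$ exists if and only if $\kappa_0<m$. Hence the de Borbon–Panov conjecture holds for $n=2$, and in every dimension when $\kappa_0<2$. Without the bound $\kappa_0<m$, it fails for every $n\geq3$.*

**Corollary E.** *If $\mathcal D\neq\emptyset$, the matroid of $\mathcal H$ has only finitely many complex realizations up to linear equivalence. Each can be defined over a number field.*

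### Method

For rational weights with $\kappa_0$ slightly above $1$, we apply Simpson's uniformization method [S1] on a Kummer cover of the kind used by Hirzebruch [Hi]. The stability estimate needed is due to de Borbon and Panov [BP2]. This produces some hyperbolic structure.

The main step is to identify that structure with the Dunkl connection. We use a Bochner argument that requires $n\ge2$. It is a branched analogue of the uniqueness of projective structures on ball quotients (Mok–Yeung, Klingler; see [Kl]). Sections 5 and 6 then vary the weights, refining arguments from [CHL, §3.1].

## 2. Preliminaries

**Residues.** Let $\nabla$ be a flat standard connection and put $\rho_L=\sum_{H\supset L}\rho_H$. By [CHL, Proposition 2.3], $\rho_L$ commutes with each of its terms. This has two consequences.

- **(R1)** If $L$ is irreducible, $\rho_L$ induces a scalar on $V/L$, because it preserves each $H\supset L$. Taking traces shows that the scalar is $\kappa_L$.
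- **(R2)** If $H\cap H'$ is reducible, then $\rho_H(V)\subset H'$. Indeed, $\rho_{H'}\rho_H=\rho_H\rho_{H'}$ vanishes on $H+H'=V$.

In the Dunkl case, (R1) says that $\rho_L$ is $\kappa_L$ times the projection onto $L^\perp$. Taking $L=0$ shows that flat sections are homogeneous of degree $\kappa_0$ and that
$$\nabla_vE=(1-\kappa_0)v.\tag{3}$$
Hence a nonzero field $gE$ is flat only if $\kappa_0=1$ and $g$ is constant. These facts also hold when $\dim V=2$.

**Local solutions.** Suppose $d-(R\,dt/t+\text{holomorphic})$ is flat near a point $x_0$ of a smooth divisor $\{t=0\}$. Suppose also that $R$ is constant and no two of its eigenvalues differ by a nonzero integer. The classical theory of regular singularities gives a unique fundamental solution
$$P\,t^R,\qquad P\text{ holomorphic},\quad P(x_0)=1.\tag{4}$$
The matrix $P$ depends continuously on parameters. Taking residues shows that $P|_{t=0}$ commutes with $R$.

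**Simpson's theorem** ([S1]; [S2, Theorem 1]). Let $(\mathcal E,\theta)$ be a stable Higgs bundle with vanishing rational Chern classes on a polarized smooth projective variety. Then $\mathcal E$ has a Hermitian metric, unique up to a constant factor, for which $D+\theta+\theta^*$ is flat. Here $D$ is the Chern connection. Such a metric is called harmonic.

## 3. A harmonic bundle on a Kummer cover

Fix a rational point $a\in\mathcal D$ with $a_0=1$. The following is the key estimate of [BP2]. We include a short proof.

**Lemma 1.** *There is $\delta>0$ such that every saturated subsheaf $F\subset T_{\mathbb P(V)}$ with $0<\operatorname{rk}F<n$ satisfies*
$$\deg F+\delta\le\sum_{H\notin\mathcal T}a_H,$$
*where $\mathcal T$ is the set of $H\in\mathcal H$ to which $F$ is tangent.*

*Proof.* Degrees are integers and $\mathcal H$ is finite, so it suffices to prove $\deg F<\sum_{H\notin\mathcal T}a_H$. Recall that $\sum_Ha_H=n+1$.

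If $\mathcal T=\emptyset$, restriction to a general line gives $\deg F\le\operatorname{rk}F+1\le n$.

Otherwise choose a maximal independent subset $H_1,\dots,H_l$ of $\mathcal T$. Then
$$F\subset T(-\log(H_1+\dots+H_l))\cong\mathcal O^{\,l-1}\oplus\mathcal O(1)^{n+1-l},$$
so $\deg F\le n+1-l$. If $\mathcal T\neq\mathcal H$, then $\sum_{\mathcal T}a_H<l$ by (1), and we are done.

If $\mathcal T=\mathcal H$, then $F$ is saturated in $\mathcal O^n$. If its degree were zero, it would be a constant subbundle. There would then be a nonzero vector field on $\mathbb P(V)$ tangent to every $H$, contrary to irreducibility. ∎

Choose a rational $\lambda>1$ so close to $1$ that $n(\lambda-1)<\delta$ and $\lambda a_L<1$ for all edges $L\neq0$. Until the end of the proof of Proposition 5, $\nabla$ is a Dunkl connection with weights $\kappa=\lambda a$. Choose an integer $N>0$ with $N\kappa_L\in\mathbb Z$ for all edges $L$.

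### The cover

Let $X\to\mathbb P(V)$ be the minimal wonderful model [DP]. Its boundary has simple normal crossings, with one component $X_L$ for each irreducible edge $L\ne0$.

Near any point, each component has a local equation of the form $\phi_H/\phi_{H'}$. Indeed, the edges whose divisors pass through the point, together with $0$, form a nested set. For each member $L$, choose $H(L)\supset L$ containing no larger member. Then $\phi_{H(L)}/\phi_{H(L^-)}$ defines $X_L$, where $L^-$ is the largest member strictly inside $L$.

Fix $H_0\in\mathcal H$ and put $\phi_0=\phi_{H_0}$. Let $Y$ be the normalization of $X$ in the field generated by all $(\phi_H/\phi_0)^{1/N}$. Locally, $Y$ is obtained by extracting $N$-th roots of the boundary equations, so it is smooth and projective. Write $\Delta$ for the Galois group and $p:Y\to\mathbb P(V)$ for the projection, and put $Y^\circ=p^{-1}U$.

### The flat bundle

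Identify $U$ with $V^\circ\cap\{\phi_0=1\}$, and pull back $(TV^\circ,\nabla)$ to $Y^\circ$.

Given $y\in Y$, choose a linear form $\psi$ not vanishing at $p(y)$. Let $\sigma$ be the lift of $p$ to $\{\psi=1\}\subset V$. Put
$$f=\phi_0(\sigma)^{-\kappa_0},\qquad s=f\sigma .$$
The function $f$ is locally meromorphic and is defined up to a root of unity. The flat sections of our bundle are $f$ times those of $\sigma^*\nabla$. By (3),
$$\nabla s=(1-\kappa_0)f\,d\sigma.\tag{5}$$

Now let $y$ be a general point over $X_L$. Choose linear coordinates $(\psi,x',x'')$ on $V$ with $L=\{x''=0\}$ and $L^\perp=\{\psi=x'=0\}$. In the chart $\psi=1$, local coordinates on $X$ are
$$x',\qquad t=x''_1,\qquad z_j=x''_j/x''_1\quad(j\ge2).$$
Local coordinates on $Y$ are $(x',w,z)$, with $w^N=t$.

The connection $\sigma^*\nabla$ has polar part $-\rho_L\,dt/t$, and $0<\kappa_L<1$. By (4), a fundamental solution for our bundle is $fPt^{\rho_L}$. This is single-valued in $w$. Hence the local system extends over $Y$, giving a flat bundle $(\mathcal V,\nabla)$ on $Y$ with a $\Delta$-action.

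With respect to $L\oplus L^\perp$, the off-diagonal blocks of $P$ are divisible by $t$. So $t^{-\rho_L}Pt^{\rho_L}$ is holomorphic and invertible on $Y$, and near $y$ we have
$$\mathcal V=f\cdot\big(L\otimes\mathcal O_Y\ \oplus\ t^{\kappa_L}L^\perp\otimes\mathcal O_Y\big).\tag{6}$$
By (5), a frame of $\mathcal V$ near $y$ is
$$s,\qquad \nabla_{\partial/\partial x'_i}s,\qquad t^{\kappa_L}\nabla_{\partial/\partial x''_j}s.\tag{7}$$

By (6) and Hartogs' theorem, near every point of $Y$ we have $s\in\mathcal V$ and $f^{-1}\mathcal V\subset V\otimes\mathcal O_Y$. Since $\sigma$ never vanishes, neither does $s$. The sections $s$ therefore span a line subbundle $\mathcal L\subset\mathcal V$ extending $\mathbb CE$.

Put $\mathcal Q=\mathcal V/\mathcal L$, and let $\theta:\mathcal L\to\mathcal Q\otimes\Omega^1_Y$ be induced by $\nabla$. Over $Y^\circ$, $\theta$ identifies $T_Y$ with $\mathcal L^{-1}\otimes\mathcal Q$. The Higgs bundle $(\mathcal L\oplus\mathcal Q,\theta)$ has the same Chern classes as the flat bundle $\mathcal V$, so they vanish rationally.

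**Lemma 2.** *This Higgs bundle is stable for some polarization of $Y$.*

*Proof.* Put $\alpha=p^*c_1(\mathcal O(1))$ and $\deg\mathcal F=c_1(\mathcal F)\alpha^{n-1}/|\Delta|$. This degree ignores divisors contracted by $p$. Since $E=\phi_0(\sigma)^{\kappa_0-1}s$, we have $\deg\mathcal L=\lambda-1$ and $\deg\mathcal Q=1-\lambda$.

Let $\mathcal F\subset\mathcal Q$ be saturated and $\Delta$-invariant, of rank $k$ with $0<k<n$. Over $Y^\circ$, the sheaf $\mathcal L^{-1}\otimes\mathcal F$ is the pullback of a saturated subsheaf $F\subset T_{\mathbb P(V)}$.

By (7), over a general point of $H$, the sheaf $\mathcal L^{-1}\otimes\mathcal Q$ consists of the $v\in p^*T_{\mathbb P(V)}$ with $dt(v)\in t^{\kappa_H}\mathcal O_Y$. Thus $\mathcal L^{-1}\otimes\mathcal F$ equals $p^*F$ there if $F$ is tangent to $H$. Otherwise it has colength $N\kappa_H$ in $p^*F$. Lemma 1 gives
$$\deg\mathcal F=\deg F+k(\lambda-1)-\lambda\sum_{H\notin\mathcal T}a_H\le n(\lambda-1)-\delta<0.$$
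So the degrees of all nonzero invariant saturated subsheaves of $\mathcal Q$ are bounded above by a negative constant.

Choose a $\Delta$-invariant ample divisor $A$ and an embedding $\mathcal Q\subset\mathcal O(lA)^{\oplus M}$. The class $klA-c_1(\mathcal F)$ is effective or zero. Hence the numbers $c_1(\mathcal F)A^j\alpha^{n-1-j}$ are bounded above independently of $\mathcal F$.

For small rational $\varepsilon>0$, all these subsheaves therefore have negative degree for the ample class $\alpha+\varepsilon A$. The maximal destabilizing subsheaf of $\mathcal Q$ is invariant, so every nonzero subsheaf of $\mathcal Q$ has negative degree for this class.

Finally, a Higgs subsheaf not contained in $\mathcal Q$ has full rank, because $\theta$ is generically an isomorphism $T_Y\otimes\mathcal L\to\mathcal Q$. ∎

Simpson's theorem now gives a harmonic metric on $\mathcal L\oplus\mathcal Q$. By uniqueness it is invariant under $\Delta$. It is also invariant under $\operatorname{diag}(-1,1)$, since $\theta$ and $-\theta$ have the same harmonic metrics. Thus $\mathcal L\perp\mathcal Q$, and the flat connection
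$$\nabla'=D+\theta+\theta^*$$
preserves the form $h'=|\cdot|^2_{\mathcal Q}-|\cdot|^2_{\mathcal L}$.

In unitary frames, $\theta$ is a column of $(1,0)$-forms $\theta_1,\dots,\theta_n$, which form a coframe on $Y^\circ$. Flatness of $\nabla'$ gives the Chern curvatures
$$F_{\mathcal Q}=-\theta\wedge\theta^*,\qquad \eta:=iF_{\mathcal L}=-i\partial\bar\partial\log|s|^2=i\sum_j\theta_j\wedge\bar\theta_j.\tag{8}$$
The form $\eta$ is smooth, closed and semipositive on $Y$, and positive on $Y^\circ$.

## 4. A vanishing theorem and the proof of Theorem B

**Lemma 3.** *If $b\in H^0(Y,\Omega^1_Y\otimes\operatorname{End}\mathcal Q)$ satisfies $b\wedge\theta=0$ and $\operatorname{tr}b=0$, then $b=0$.*

*Proof.* On $Y^\circ$, write $b_{ij}=\sum_kb_{ijk}\theta_k$ in unitary frames. The hypotheses say that $b_{ijk}=b_{ikj}$ and $\sum_ib_{iik}=0$. Put $\gamma=\theta^*\wedge b$. Its entries
$$\gamma_j=\sum_{i,k}b_{ijk}\,\bar\theta_i\wedge\theta_k$$
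are $\eta$-primitive $(1,1)$-forms, because $\sum_ib_{iji}=0$.

Since $b$ is holomorphic, $Db$ has type $(2,0)$. By (8) and $b\wedge\theta=0$,
$$D^2b=F_{\mathcal Q}\wedge b-b\wedge F_{\mathcal Q}=-\theta\wedge\gamma.$$
Therefore
$$d\operatorname{tr}(Db\wedge b^*)=\sum_{i,j}(Db)_{ij}\wedge\overline{(Db)_{ij}}\;-\;\sum_j\gamma_j\wedge\bar\gamma_j .$$

Multiply by $\eta^{n-2}$ and integrate over the compact manifold $Y$. The left side gives zero. By the pointwise Hodge–Riemann relations, $\beta\wedge\bar\beta\wedge\eta^{n-2}$ is positive for a nonzero $(2,0)$-form $\beta$, and negative for a nonzero primitive $(1,1)$-form. Hence $\gamma=0$ on $Y^\circ$, so every $b_{ijk}$ vanishes. ∎

**Proposition 4.** *The Dunkl connection $\nabla$ with weights $\lambda a$ has a flat hyperbolic form.*

*Proof.* Let $\mathcal V'$ be the holomorphic flat bundle defined by $\nabla'$. It contains $\mathcal L$ as a holomorphic subbundle, with quotient $\mathcal Q$ and second fundamental form $\theta$. Over $Y^\circ$, define $J:\mathcal V\to\mathcal V'$ by
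$$J(s)=s,\qquad J(\nabla_us)=\nabla'_us .$$
This is independent of the generator $s$ and is $\Delta$-equivariant. It induces the identity on $\mathcal L$ and on $\mathcal Q$.

*Step 1: $J$ extends to an isomorphism over $Y$.* Work at a general point $y$ over $X_L$, and put $e=N\kappa_L$. By (7), we must show that $w^e\nabla'_{\partial/\partial x''_j}s$ is holomorphic.

The stabilizer of $y$ in $\Delta$ acts by $w\mapsto\zeta w$, with $\zeta^N=1$. If $s$ has character $\chi$, then the members of the frame (7) have characters $\chi$ and $\chi\zeta^e$. The fibres $\mathcal V_y$ and $\mathcal V'_y$ are isomorphic representations of this finite group. So $\mathcal V'$ has a local flat frame with the same characters.

Let $\Phi'$ be the coordinate vector of $s$ in that frame. Its Taylor series in $w$ involves only exponents congruent to $0$ or $-e$ modulo $N$. Hence
$$\Phi'=\Phi'_0(x',z)+w^{N-e}\Phi'_1(x',w,z),$$
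with $\Phi_0'$ and $\Phi_1'$ holomorphic.

We claim that $\Phi'_0$ is independent of $z$. The function $-\log|s|^2$ is single-valued and plurisubharmonic on $p^{-1}\{\psi\ne0\}$. It is therefore locally constant on each compact fibre of $p$. The submanifolds $\{w=0,\ x'=\text{const}\}$ lie in such fibres. Along them, $\theta=0$ by (8), and $Ds=(\partial\log|s|^2)s=0$. Thus $\nabla's=0$ along them, which proves the claim.

The vector fields $t\,\partial/\partial x''_j$ are holomorphic combinations of $w\,\partial/\partial w$ and the $\partial/\partial z_k$. They kill $\Phi'_0$ and preserve divisibility by $w^{N-e}$. Hence $w^e\,\partial\Phi'/\partial x''_j$ is holomorphic.

So $J$ extends in codimension one, and hence everywhere. It is an isomorphism because it is the identity on $\mathcal L$ and $\mathcal Q$.

*Step 2: $J$ is flat.* The difference $B=J^{-1}\nabla'J-\nabla$ is a $\Delta$-invariant holomorphic $1$-form on $Y$ with values in $\operatorname{End}\mathcal V$. It satisfies
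$$Bs=0,\qquad \nabla B+B\wedge B=0.$$
Differentiating the first identity and using the second gives $B\wedge\nabla s=0$. So $B$ induces a form $b$ on $\mathcal Q$ with $b\wedge\theta=0$.

The invariant holomorphic form $\operatorname{tr}b$ descends to the rational variety $X$, so it vanishes. Lemma 3 gives $b=0$.

Thus $Bv=\beta(v)s$ for a $\mathcal V^*$-valued $1$-form $\beta$, and $B\wedge B=0$. Reducing $\nabla B=0$ modulo $\mathcal L$ gives $\theta_i\wedge\beta(v)=0$ for all $i$. Since $n\ge2$, this forces $\beta=0$.

So $\nabla$ preserves $J^*h'$. This form is $\Delta$-invariant and descends to a form $h$ over $U$. The rule $h_{cx}=|c|^{-2\kappa_0}h_x$ extends it to a flat form on $V^\circ$, of signature $(n,1)$ and negative on $E$. ∎

Let $W$ be the set of tuples $(B_H)_{H\in\mathcal H}$ of endomorphisms of $V$ such that:

- $B_H|_H=0$;
- $B_L=\sum_{H\supset L}B_H$ induces a scalar on $V/L$ for every irreducible edge $L$, including $L=0$;
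- $B_H(V)\subset H'$ whenever $H\cap H'$ is reducible.

These conditions are linear, so $W$ is a complex vector space. By (R1) and (R2), it contains the residues of every flat standard connection.

**Proposition 5.** *The trace map $W\to\mathbb C^{\mathcal H}$ is injective.*

*Proof.* Suppose all $B_H$ have trace zero. Then $B_L(V)\subset L$ for every irreducible $L$. In particular $\sum B_H=0$, so $B=\sum\omega_HB_H$ descends to $U$. Writing $B_H=v_H\otimes\phi_H$, we obtain
$$B\sigma=\sum_HB_H\,d\sigma=0,\qquad B\wedge d\sigma=0,\qquad\operatorname{tr}B=0.\tag{9}$$

We show that $B$ is holomorphic on $Y$ with values in $\operatorname{End}\mathcal V$. Near a general point over $X_L$, we have $B=B_L\,dt/t+\text{holomorphic}$. Decompose $B$ into blocks for $V=L\oplus L^\perp$.

The diagonal blocks are holomorphic. The block $L^\perp\to L$ has at most a simple pole in $w$, which (6) allows. It remains to show that the block $C:L\to L^\perp$ is divisible by $t^{\kappa_L}$.

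Only hyperplanes $H\not\supset L$ contribute to $C$. Group them by the edge $I=H\cap L$. The forms $\omega_H$ within one group have the same restriction to $L$, and their coefficients sum to $B_I-B_L$. This operator preserves $L$:

- If $I$ is irreducible, then $B_I(V)\subset I\subset L$.
- If $I$ is reducible, the group consists of a single hyperplane $H'$, and $H\cap H'$ is reducible for every $H\supset L$. So $B_{H'}(V)\subset L$.

Hence the pullback of $C$ to $X_L$ vanishes, and the entries of $C$ lie in $t\,\Omega^1_X+\mathcal O_X\,dt$. On $Y$ they are divisible by $w^{N-1}$, and therefore by $t^{\kappa_L}$. This proves that $B$ is holomorphic.

By (5), (9) and Lemma 3, $B$ takes values in $\mathcal L$. Taking the residue along $H$ gives $v_H\in\mathbb Cx$ for general $x\in H$. Since $\dim H\geq2$, we get $v_H=0$. ∎

**Proof of Theorem B.** The image of the trace map contains $\mathcal D$, and hence its span $K$. Let $\kappa\mapsto(\rho_H^\kappa)$ be the linear inverse of the trace map on $K$. Assertion 2 follows from injectivity. Flatness is a polynomial condition that holds on the open set $\mathcal D\subset K$, so it holds on $K$.

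The monodromy matrices of $\nabla^\kappa$ depend real-analytically on $\kappa$. Invariance of a Hermitian form under a finite set of generators is a real linear system. The existence of a nonzero solution is equivalent to the vanishing of its maximal minors.

For each rational $a\in\mathcal D$ with $a_0=1$, Proposition 4 shows that these minors vanish at $\lambda a$ for all rational $\lambda>1$ near $1$. They therefore vanish on $\mathbb Ra$. The closure of the union of these lines contains $\mathcal D$, so the minors vanish identically on $K$. ∎

## 5. Irreducibility below $m$

From now on, $\kappa\in\mathcal D\cap(0,1)^{\mathcal H}$ and $\nabla=\nabla^\kappa$.

**Proposition 6.** *Suppose $\kappa_0<m$. If $\mathcal F\subset TV^\circ$ is a nonzero proper flat subbundle, then $\kappa_0=1$ and $\mathcal F=\mathbb CE$.*

*Proof.* Let $k=\operatorname{rk}\mathcal F$. By (4), the monodromy around $H$ is a complex reflection with eigenvalue $e^{2\pi i\kappa_H}\neq1$. Let $S$ be the set of $H$ for which it acts nontrivially on $\mathcal F$. We first show that $S=\emptyset$.

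A multivalued flat generator of $\bigwedge^k\mathcal F$ has the form $\prod_{H\in S}\phi_H^{\kappa_H}\cdot\Xi$. Meridians generate $\pi_1(V^\circ)$, so $\Xi$ is single-valued. By (4) it is holomorphic along each $H^\circ$. Thus $\Xi$ is a $\bigwedge^kV$-valued polynomial of degree $k\kappa_0-\sum_S\kappa_H$. This degree is nonnegative, so $S\ne\mathcal H$. Moreover,
$$d\Xi=\sum_H\omega_H\big(\rho_H-\kappa_H\mathbf 1_{H\in S}\big)\Xi,\tag{10}$$
where $\rho_H$ acts as a derivation.

Suppose $S\neq\emptyset$. By (R2), hyperplanes with reducible intersection have orthogonal normals. Since $\mathcal H$ is irreducible, some irreducible codimension-two edge $L$ lies both in a member of $S$ and in a nonmember. Let $S_L$ and $T_L$ be the sets of members and nonmembers of $S$ that contain $L$.

The lowest-order Taylor term of $\Xi$ at a point of $L^\circ$ satisfies (10), with the sum restricted to $H\supset L$. This restricted equation preserves the decomposition
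$$\textstyle\bigwedge^kV=\bigoplus_{i=0}^2\bigwedge^{k-i}L\otimes\bigwedge^iL^\perp .$$
Its solutions in the summands $i=0$ and $i=2$ are constant multiples of $\prod_{S_L}\phi_H^{-\kappa_H}$ and $\prod_{T_L}\phi_H^{\kappa_H}$ respectively. Neither product is a polynomial.

So the restricted equation has a nonzero polynomial solution $Z$ with values in $L^\perp$. It is constant along $L$, so we regard it as a vector field on the plane $L^\perp$. It is homogeneous of degree
$$d=\kappa_L-\sum_{S_L}\kappa_H=\sum_{T_L}\kappa_H-\kappa_L .$$

Taking residues shows that $Z$ is tangent to each line of $T_L$. Also $Z\wedge E\ne0$: otherwise $\prod_{S_L}\phi_H^{\kappa_H}\cdot Z$ would be a flat nonconstant multiple of the Euler field of the plane, contrary to (3). The binary form $Z\wedge E$ has degree $d+1$ and vanishes on $|T_L|$ lines. Hence $d\ge|T_L|-1$.

On the other hand, $\kappa_H<\kappa_L$ for $H\supset L$, because $\rho_L-\rho_H$ is positive definite on $L^\perp$. Use this for one member of $T_L$, and $\kappa_H<1$ for the others. This gives $d<|T_L|-1$, a contradiction.

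Thus $S=\emptyset$ and $\mathcal F$ has trivial monodromy. By (4), its flat sections extend holomorphically and are tangent to every $H$. They are therefore polynomial vector fields of degree $\kappa_0<m$, and hence multiples of $E$. Now apply (3). ∎

## 6. The signature

Consider the convex sets
$$\mathcal C_-=\{\kappa\in\mathcal D\cap(0,1)^{\mathcal H}:\kappa_0<1\},\qquad \mathcal C_+=\{\kappa\in\mathcal D\cap(0,1)^{\mathcal H}:1<\kappa_0<m\}.$$
By Theorem B, Proposition 6 and Schur's lemma, at each point of these sets the flat Hermitian forms make up a real line spanned by a nondegenerate form. This line varies continuously with $\kappa$. On each set we may therefore choose a continuous generator $h_\kappa$, and its signature is constant.

### The elliptic and parabolic cases

As $\lambda\to0$, the monodromy of $\nabla^{\lambda\kappa}$ along a meridian of $H$ is $1+2\pi i\lambda\rho_H+O(\lambda^2)$. So every $\rho_H$ is self-adjoint for any nonzero limit of the normalized forms $h_{\lambda\kappa}$. Such a limit differs from the Dunkl inner product by an operator commuting with all the $\rho_H$, which must be scalar. Hence $h_\kappa$ is definite on $\mathcal C_-$.

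If $\kappa_0=1$, letting $\lambda\uparrow1$ gives a nonzero positive semidefinite flat form. It is not definite, since the orthogonal complement of the flat field $E$ would contradict Proposition 6. By the same proposition, its kernel is $\mathbb CE$.

### Behaviour along a hyperplane

Let $h$ be a nondegenerate flat form, and suppose $\kappa_0\ne1$. Near $x_0\in H^\circ$, put $t=\phi_H$ and use the flat frame $Pt^{\rho_H}$. In this frame $h$ is a constant form $\hat h$ on $V$. Monodromy invariance makes $H$ and $H^\perp$ orthogonal for $\hat h$.

Since $E$ is tangent to $H$, its coordinate vector is
$$\Phi=t^{-\rho_H}P^{-1}E=t^{1-\kappa_H}u+\Psi,\tag{11}$$
where $u$ and $\Psi$ are holomorphic with values in $H^\perp$ and $H$ respectively, and $\Psi(x_0)=x_0$. By (3), $d\Phi=(1-\kappa_0)t^{-\rho_H}P^{-1}$. Therefore $u(x_0)\neq0$, and $d\Psi|_H$ is invertible at $x_0$.

In particular, the function
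$$q:=h(E,E)=|t|^{2-2\kappa_H}\hat h(u,u)+\hat h(\Psi,\Psi)$$
extends continuously over $H^\circ$. For $h=h_\kappa$, the extension is jointly continuous in the point and in $\kappa$.

Call a two-dimensional subspace $\Lambda\subset V$ *general* if it meets each codimension-two edge only in $0$. Every point of $V^\circ\cup\bigcup H^\circ$ lies on a general plane.

**Lemma 7.** *If $h$ has signature $(n,1)$ and $q\le0$ on $\Lambda\setminus0$, for a general plane $\Lambda$, then $q<0$ on $\Lambda\setminus0$.*

*Proof.* A holomorphic map from a connected manifold to the closed ball is either constant or takes values in the open ball.

Near a point of $\Lambda\cap V^\circ$, the coordinate vector of $E$ in a flat frame is an immersion, by (3). Its projectivization is therefore nonconstant on $\Lambda$, and so $q<0$ there.

Let $x_0\in\Lambda\cap H^\circ$. Then $\hat h(x_0,x_0)\le0$, so the nondegenerate form $\hat h|_H$ is not positive definite. Hence $\hat h$ is positive on $H^\perp$. It follows that $\hat h(\Psi,\Psi)<0$ at nearby points of $\Lambda\setminus H$. Applying the same principle to $[\Psi]$ gives $q(x_0)<0$. ∎

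### The hyperbolic case

The set $\mathcal C_+$ contains a weight covered by Proposition 4. We may therefore take $h_\kappa$ of signature $(n,1)$ throughout $\mathcal C_+$.

Fix a general plane $\Lambda$, and consider the set of $\kappa\in\mathcal C_+$ for which $q<0$ on $\Lambda\setminus0$. It is open, by homogeneity of $q$ and compactness of the unit sphere of $\Lambda$. It is closed by Lemma 7, and nonempty by Proposition 4 and Lemma 7. So it is all of $\mathcal C_+$.

Letting $\Lambda$ vary shows that $h_\kappa$ is hyperbolic for every $\kappa\in\mathcal C_+$.

### Cone metrics and the upper bound

**Lemma 8.** *If $\kappa_0\neq1$, an elliptic or hyperbolic form induces a cone metric of type $\kappa$, with $\epsilon=1$ or $\epsilon=-1$ respectively.*

*Proof.* By (3), $[\Phi]$ is a multivalued local biholomorphism from $U$ to projective space or to the ball. Pull back the metric defined by $\hat h$.

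Near $x_0\in H^\circ$, choose $\hat h$-orthonormal coordinates with the zeroth axis along $\Psi(x_0)$ and the first along $H^\perp$. In the hyperbolic case the zeroth axis is negative, by Lemma 7. By (11), the affine coordinates of $[\Phi]$ are $(z_1^{1-\kappa_H},z_2,\dots,z_n)$, where
$$z_1=t\,(u_1/\Psi_0)^{1/(1-\kappa_H)},\qquad z_j=\Psi_j/\Psi_0\quad(j\geq2).$$
These functions form a chart, because $u(x_0)\ne0$ and $d\Psi|_H$ is invertible at $x_0$. ∎

**Proposition 9.** *If any cone metric of type $\kappa$ exists, then $\epsilon$ is the sign of $1-\kappa_0$, and $\kappa_0<m$.*

*Proof.* We use the following principle. A nonnegative plurisubharmonic function on $V^\circ$ that is locally bounded near every $H^\circ$ and homogeneous of degree at most $0$ is constant. Indeed, it extends plurisubharmonically across the $H^\circ$, and then across codimension two. By homogeneity it is bounded on $V$, and hence constant.

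Let $g$ be the metric and $\eta$ its Kähler form. Let $\mu$ be the contraction of a constant holomorphic volume form on $V$ with $E$. Define $\nu>0$ on $V^\circ$ by
$$\eta^n=\nu^{-(n+1)}\prod_H|\phi_H|^{-2\kappa_H}\,|\mu|^2 .$$
Then $\nu$ is homogeneous of degree $2(1-\kappa_0)$. By the local model, $\log\nu$ is locally bounded near each $H^\circ$. Since $\operatorname{Ric}\eta=\epsilon(n+1)\eta$, we have $i\partial\bar\partial\log\nu=\epsilon\eta$.

If $\epsilon=0$, the principle applied to $\nu$ or $\nu^{-1}$ gives $\kappa_0=1$. Otherwise, applied to the nonconstant function $\nu^\epsilon$, it gives $\epsilon(1-\kappa_0)>0$.

It remains to show that $\kappa_0<m$ when $\epsilon=-1$. Take a field $Z$ of degree $m$, tangent to every $H$, with $Z\wedge E\neq0$. Let $Z'$ be its image in the pullback of $TU$ to $V^\circ$, and put $\varphi=\nu|Z'|_g^2$.

This function is homogeneous of degree $2(m-\kappa_0)$. It is locally bounded near each $H^\circ$, because $Z$ is tangent to $H$. Where $Z'\neq0$, the curvature tensor of the ball gives
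$$i\partial\bar\partial\log|Z'|_g^2\ \ge\ \eta+i\,\xi\wedge\bar\xi,\qquad \xi=g(\cdot,Z')/|Z'|_g\neq0 .$$
Thus $i\partial\bar\partial\log\varphi\ge i\,\xi\wedge\bar\xi$. So $\varphi$ is plurisubharmonic and nonconstant, and the principle gives $m>\kappa_0$. ∎

## 7. Conclusion of the proofs

**Proof of Theorem C.** The existence statements were proved in Section 6.

Suppose a hyperbolic form exists. Then $\kappa_0\neq1$, since otherwise the orthogonal complement of $E$ would contradict Proposition 6. Lemma 8 and Proposition 9 now give $1<\kappa_0<m$.

Let $n=2$, and let $n_H$ be the number of one-dimensional edges in $H$. Irreducibility and (R2) give $\tau_H\geq1$. So (2) writes $\kappa_0$ as a sum of $n_H-1$ weights, and $\kappa_0<n_H-1$.

Take $Z$ of degree $m$ as in the definition of $m$. If $Z\wedge E$ is not identically zero on some $H$, it restricts there to a binary form of degree $m+1$ vanishing on $n_H$ lines. Hence $m\ge n_H-1>\kappa_0$. Otherwise $\prod\phi_H$ divides $Z\wedge E$, and $m\ge|\mathcal H|-1>|\mathcal H|/3>\kappa_0$. ∎

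**Proof of Theorem A.** If $1<\kappa_0<m$, Theorem C supplies (H), and [CHL, 6.2] applies.

Conversely, suppose the conclusion of that theorem holds. A lattice in $\mathrm U(n,1)$ fixes no nonzero vector. So by (3), $\kappa_0\neq1$ and the developing map carries $E$ to $(1-\kappa_0)$ times the Euler field. The pullback of the invariant form is then hyperbolic, and Theorem C gives $1<\kappa_0<m$. The statement for $\dim V=3$ is the last clause of Theorem C. ∎

**Proof of Corollary D.** Necessity is Proposition 9. Sufficiency follows from Theorem C and Lemma 8 when $\kappa_0\ne1$, and from [BP3, Theorem 1.1] when $\kappa_0=1$.

The braid arrangement $A_{n+1}$ with constant weight $c$ is Dunkl, with $\kappa_0=(n+2)c/2$ and $m=2$. For $n\geq3$, every $c\in[4/(n+2),1)$ is therefore a counterexample to the unrestricted conjecture. ∎

**Proof of Corollary E.** Fix a rational $\kappa\in\mathcal D$. By (1), every realization of the matroid carries a Dunkl connection with these weights.

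An automorphism of the field $\mathbb C$ takes this connection to a flat standard connection with the same weights on another realization. By Theorem B, that connection is again Dunkl. Hence every conjugate of a number $\operatorname{tr}(\pi_{H_1}\cdots\pi_{H_k})$ is the trace of a product of rank-one orthogonal projections, and has absolute value at most $1$. These traces are therefore algebraic, since a transcendental number has unbounded conjugates.

The tuple $(\pi_H)$ acts irreducibly on $V$, so finitely many such traces determine it up to conjugacy [Pr]. The realization variety is thus a countable union of $\mathrm{GL}(V)$-orbits, and hence a finite union.

All stabilizers consist of scalars, so the orbits have equal dimension and are the irreducible components. The variety is defined over $\mathbb Q$, so each component contains a $\overline{\mathbb Q}$-point. ∎

**Example.** The following arrangement of 18 hyperplanes in $\mathbb C^4$ underlies the $\vee$-systems of type $AB_4$ [FV]. It is not a reflection arrangement. For $0<c<b<1$, assign these weights:

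| Linear forms | Weight |
|---|---|
| $x_1,\ x_2,\ x_3$ | $b$ |
| $x_4$ | $c$ |
| $x_i\pm x_j$ with $i<j\le3$ | $(b-c)/2$ |
| $x_4\pm x_1\pm x_2\pm x_3$ | $(3b+c)/4$ |

Equations (2) hold with $\kappa_0=3b$. Give $V^*$ the diagonal inner product with entries $1,1,1,(3b-c)/(b+c)$. Then $\sum\kappa_H\pi_H=3b$, which implies the inequalities in (1) by [BP4, §2.2].

The arrangement contains a copy of $D_4$, so $m\ge3>\kappa_0$. By Theorem C, this two-parameter family is hyperbolic exactly when $b>1/3$.
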